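\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large sets with small distance sets]{Large Sets with Small Distance Sets\\ in Smooth Strictly Convex Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $d\ge3$ Falconer's distance conjecture is false for smooth strictly convex norms, and that the exact threshold for this class of norms is $d-1$. For each $s<d-1$ we construct a $C^\infty$ strictly convex norm on $\R^d$, with positive curvature almost everywhere, and a compact set of Hausdorff dimension at least $s$ whose distance set in that norm is null. Conversely, dimension greater than $d-1$ forces a distance set of positive measure in every smooth norm, and for real analytic norms dimension greater than $(d+1)/2$ is enough. For every $\alpha\in(0,1)$ and $d\ge2$ we also construct counterexamples of dimension arbitrarily close to $d-\alpha$ in strictly convex norms of class $C^{1,\alpha}$.
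\end{abstract}
\maketitle

\section{Introduction and statement of results}

In 1985 Falconer \cite{F85} used shrinking neighborhoods of lattices to build compact sets of dimension $d/2$ in $\R^d$ which determine very few distances. (Dimension, written $\dim$, means Hausdorff dimension.) For a norm $N$ on $\R^d$, the \emph{distance set} of a compact set $E$ is
\[
\Delta_N(E):=\{N(x-y):x,y\in E\},
\]
and in his examples the Euclidean distance set has Lebesgue measure zero. He proved that this cannot happen when $\dim E>(d+1)/2$. The assertion that it cannot happen when $\dim E>d/2$ became known as Falconer's conjecture. A proof for the Euclidean norm in all dimensions $d\ge2$ was recently given by OpenAI \cite{OAI}; see also \cite{BIY}.

For other norms the answer depends on the shape of the unit sphere. If the sphere is smooth and has positive Gaussian curvature everywhere, then the bound $(d+1)/2$ remains valid \cite{IMT}. Guth, Iosevich, Ou and Wang \cite{GIOW} obtained the bound $5/4$ for such norms in the plane, and suggested that the full conjecture may hold for them. Polyhedral norms lie at the other extreme. Extending work of Konyagin and {\L}aba \cite{KL}, Falconer \cite{F04} showed that each of them admits a set of dimension $d$ with null distance set; see also \cite{ABW}. Konyagin and {\L}aba pointed out that they knew no counterexample in a \emph{strictly convex} norm, that is, a norm whose unit sphere contains no segment. Bishop, Drillick and Ntalampekos \cite{BDN} later found a strictly convex $C^1$ norm which admits a set of dimension $d$ with null distance set. To our knowledge theirs is the most regular counterexample in the literature.

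This leaves open whether the conjecture holds for norms which are both \emph{smooth and strictly convex}. The norms in \cite{BDN} are very well approximated by polyhedral norms, and that mechanism is no longer available: a smooth sphere always contains an open piece of positive curvature. A counterexample has to be a large set whose differences stay away from all such pieces.

We show that such sets exist as soon as $d\ge3$. Regularity of a norm always refers to $\R^d\setminus\{0\}$, and smooth means $C^\infty$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<s<d-1$. There exist a smooth strictly convex norm $N$ on $\R^d$ and a compact set $E\subset\R^d$ with $\dim E\ge s$ such that $\Delta_N(E)$ has Lebesgue measure zero.

Moreover, the unit sphere of $N$ has positive Gaussian curvature outside a compact, totally disconnected set of surface measure zero.
\end{theorem}

In particular, for $d\ge4$ even the bound $(d+1)/2$ fails if positive curvature is assumed only almost everywhere. Our next result shows that the range of $s$ is the right one, and that for $d\ge4$ smoothness cannot be improved to analyticity.

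\begin{theorem}\label{thm:positive}
Let $N$ be a smooth norm on $\R^d$ and let $E\subset\R^d$ be compact. Then $\Delta_N(E)$ has positive Lebesgue measure in each of the following cases:
\begin{enumerate}
\item[(i)] $d\ge3$ and $\dim E>d-1$;
\item[(ii)] $d\ge5$ and $\dim E>d-1-\e_N$, where $\e_N>0$ depends only on $N$;
\item[(iii)] $d\ge2$, $N$ is real analytic and $\dim E>(d+1)/2$.
\end{enumerate}
\end{theorem}

By (ii), when $d\ge5$ the norm in Theorem \ref{thm:main} must depend on $s$, and $s=d-1$ cannot be reached. Theorem \ref{thm:main} and part (i) together determine the threshold.

\begin{corollary}\label{cor:threshold}
Let $d\ge3$ and $s>0$. The statement ``every compact $E\subset\R^d$ with $\dim E>s$ has a distance set of positive measure in every smooth strictly convex norm'' is true if and only if $s\ge d-1$.
\end{corollary}

In the plane, Theorem \ref{thm:main} does not contradict the conjecture. There we obtain counterexamples in every H\"older class below $C^{1,1}$. The same construction shows that Theorem \ref{thm:positive} (i) fails in these classes.

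\begin{theorem}\label{thm:holder}
Let $d\ge2$, $0<\alpha<1$ and $0<s<d-\alpha$. There exist a strictly convex norm $N$ of class $C^{1,\alpha}$ on $\R^d$ and a compact set $E\subset\R^d$ with $\dim E\ge s$ such that $\Delta_N(E)$ has Lebesgue measure zero.
\end{theorem}

Both constructions grow out of an idea of Coen, Gillman, Keleti, King and Zhu \cite{CGKKZ}, who built large sets whose projections to countably many lines are small and injective. They treat the lines one at a time, at widely separated scales. Confining a projection to a thin neighborhood of an arithmetic progression makes it small, and giving each piece of the set its own offset inside the gaps of the progression makes it injective.

Injectivity matters for distances because the function $v\mapsto|a\cdot v|$ bends only on the hyperplane $a^\perp$. If $x\mapsto a\cdot x$ is injective on $E$, then the nonzero differences of $E$ never meet the bend. To prove Theorem \ref{thm:holder} we use offsets to make a whole Cantor family of projections injective, and average $|a\cdot v|$ over the family. To prove Theorem \ref{thm:main} we apply the offsets to the facets of a polytope. This moves all of its lower dimensional faces away from the directions of $E$, so that they can be rounded off without changing any distance.

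The proofs appear in order of increasing difficulty. Section \ref{sec:positive} contains the proof of Theorem \ref{thm:positive}, and Section \ref{sec:holder} that of Theorem \ref{thm:holder}. The set $E$ of Theorem \ref{thm:main} is built in Section \ref{sec:construction}, and in Section \ref{sec:computations} we estimate its dimension and assemble the norm.

\section{Proofs of the positive results}\label{sec:positive}

Call a nonzero finite Borel measure \emph{$\sigma$-Frostman} if it has compact support and gives mass $O(r^\sigma)$ to balls of radius $r$, uniformly in the center. By Frostman's lemma, a compact set of dimension greater than $\sigma$ carries such a measure.

\subsection{Two lemmas}

The first lemma is a standard form of Falconer's argument; compare \cite{EIT}.

\begin{lemma}\label{lem:oscillatory}
Let $\mu$ be a $\sigma$-Frostman measure on $\R^n$ with support $A$. Let $F$ be a smooth real function on an open neighborhood $O$ of a point $(x_0,y_0)\in A\times A$, and suppose that the matrix $(\partial_{x_i}\partial_{y_j}F)$ has rank at least $q\ge1$ at this point. If $\sigma>n-(q-1)/2$, then $F((A\times A)\cap O)$ has positive Lebesgue measure.
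\end{lemma}

\begin{proof}
H\"ormander's theorem \cite{H} states that an operator on $L^2(\R^q)$ with kernel $ae^{i\lambda F}$, where $a$ is smooth and compactly supported and the mixed Hessian of $F$ is invertible on $\supp a$, has norm $O(\lambda^{-q/2})$. The bound is locally uniform in smooth parameters. We choose an invertible $q\times q$ minor at $(x_0,y_0)$ and freeze the other variables. This gives the same bound on $L^2(\R^n)$ for every smooth amplitude supported in a small neighborhood of $(x_0,y_0)$.

Let $\psi\ge0$ be such an amplitude with $\psi(x_0,y_0)>0$, and let $\nu\ne0$ be the image of $\psi\,d(\mu\times\mu)$ under $F$. For $\lambda\ge1$ put $T=(1-\lambda^{-2}\sum_i\partial_i^2)^n$ and $g=T^{-1}\mu$. The Frostman condition gives $\int_{|\xi|\le r}|\widehat\mu|^2=O(r^{n-\sigma})$ for $r\ge1$ (see \cite[Section 3.8]{M}), so $\|g\|_2^2=O(\lambda^{n-\sigma})$. Also $T_xT_y(\psi e^{i\lambda F})=e^{i\lambda F}\sum_{j=0}^{4n}\lambda^{-j}a_j$, where the $a_j$ are smooth, independent of $\lambda$, and supported in $\supp\psi$. Therefore
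\[
\Big|\int e^{i\lambda t}\,d\nu(t)\Big|
=\Big|\iint T_xT_y(\psi e^{i\lambda F})\,g(x)g(y)\,dx\,dy\Big|
=O(\lambda^{n-\sigma-q/2}).
\]
The exponent is less than $-1/2$, so $\nu$ has a density in $L^2$.
\end{proof}

For the rest of this section $N$ is a smooth norm and $G=N^2$. The Hessian $D^2G$ is even and homogeneous of degree $0$, and the mixed Hessian of $G(x-y)$ is $-D^2G(x-y)$. If $G(E-E)$ has positive measure, then so does $\Delta_N(E)$.

\begin{lemma}\label{lem:curvedpoint}
Every nonzero linear subspace $H$ contains a vector $v\ne0$ such that $D^2G(v)$ is positive definite on $H$.
\end{lemma}

\begin{proof}
Let $v$ minimize $G$ on the Euclidean unit sphere of $H$. The function $G(x)-G(v)|x|^2$ is nonnegative on $H$ and vanishes at $v$. Hence $D^2G(v)\ge2G(v)I$ on $H$.
\end{proof}

\subsection{Smooth norms}

We use the following familiar observation. If $U$ is a symmetric open cone, $e\in U$, and $A-A$ misses $U$, then $A$ is the graph of a Lipschitz function over a subset of $e^\perp$. The Lipschitz constant depends only on $U$ and $e$.

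\begin{proof}[Proof of Theorem \ref{thm:positive}, part (i)]
Let $A\subset E$ be the support of a $\sigma$-Frostman measure with $\sigma>d-1$. The open cone on which $D^2G$ is invertible is nonempty by Lemma \ref{lem:curvedpoint}. Since $\dim A>d-1$, this cone meets $A-A$. As $d-1\ge(d+1)/2$, Lemma \ref{lem:oscillatory} applies to $G(x-y)$ with $n=q=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}, part (ii)]
Let $U$ be the open cone on which $D^2G$ has rank at least $d-1$. By Lemma \ref{lem:curvedpoint} it meets every hyperplane through the origin. Fix $e\in U$ and identify $e^\perp$ with $\R^{d-1}$. We claim that there is an integer $l\ge2$ with the following property: if $A-A$ misses $U$ and an axis-parallel cube in $\R^{d-1}$ is divided into $l^{d-1}$ equal subcubes, then the projection of $A$ misses one of the subcubes.

Suppose not. After translating and scaling, we have for each $l$ a set $A_l$ whose differences miss $U$ and whose projection meets all $l^{d-1}$ subcubes of the unit cube. Extend the corresponding Lipschitz functions to $\R^{d-1}$ and normalize them to vanish at $0$. A subsequence converges uniformly on the unit cube to a Lipschitz function $f$. Since $U$ is open, the differences of the graph of $f$ miss $U$. At a point where $f$ is differentiable, the tangent space of the graph is then a hyperplane missing $U$. This contradiction proves the claim.

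It follows that $\dim A\le s_0:=\log(l^{d-1}-1)/\log l<d-1$ whenever $A-A$ misses $U$. If $\dim E>\max\{s_0,(d+2)/2\}$, we may therefore argue as in part (i), with $n=d$ and $q=d-1$. For $d\ge5$ this maximum is less than $d-1$.
\end{proof}

\subsection{Real analytic norms}

\begin{proof}[Proof of Theorem \ref{thm:positive}, part (iii)]
Take a $\sigma$-Frostman measure on $E$ with $\sigma>(d+1)/2$. Let $n\le d$ be the least dimension of a real analytic submanifold of $\R^d$ to which it gives positive mass. Since $\sigma>1$, we have $n\ge2$. Some piece of positive mass is a Lipschitz analytic graph over an open ball $U\subset\R^n$; let $\gamma:U\to\R^d$ be the graph map. Projecting the measure on this piece to $U$ gives a $\sigma$-Frostman measure $\mu$, and $\gamma(U\cap\supp\mu)\subset E$.

If $f\not\equiv0$ is analytic on a ball in $U$, then each zero of $f$ lies on one of the countably many analytic hypersurfaces $\{\partial^\beta f=0,\ \nabla\partial^\beta f\ne0\}$. By the minimality of $n$, the zero set of $f$ is $\mu$-null.

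The function $F(x,y)=G(\gamma(x)-\gamma(y))$ is analytic on the connected set $\{(x,y)\in U^2:x\ne y\}$. Up to sign, the determinant of its mixed Hessian is
\[
h(x,y)=\det\big(D\gamma(x)^{T}\,D^2G(\gamma(x)-\gamma(y))\,D\gamma(y)\big).
\]
Fix $y$, and let $v=D\gamma(y)w$ be given by Lemma \ref{lem:curvedpoint} for the image of $D\gamma(y)$. By homogeneity, $h(y+tw,y)$ has a positive limit as $t\to0$. Thus $h\not\equiv0$.

Choose disjoint open balls $U_1,U_2\subset U$ of positive $\mu$-measure. By analyticity there is $y_1\in U_2$ such that $h(\cdot,y_1)\not\equiv0$ on $U_1$. Since zero sets are null, there is $x_0\in U_1\cap\supp\mu$ with $h(x_0,y_1)\ne0$, and then $y_0\in U_2\cap\supp\mu$ with $h(x_0,y_0)\ne0$. As $\sigma>(n+1)/2$, Lemma \ref{lem:oscillatory} applies with $q=n$.
\end{proof}

\section{Norms of class $C^{1,\alpha}$}\label{sec:holder}

This section proves Theorem \ref{thm:holder}. We begin with a lemma that will also be used for Theorem \ref{thm:main}.

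\subsection{From small projections to small distance sets}

\begin{definition}
A compact set $E\subset\R^d$ is \emph{lattice-like} if for every $\e>0$ there is $\delta\in(0,1]$ such that each point of $E-E$ lies within $\e\delta$ of $\delta\Z^d$. A norm $Q$ is \emph{rational on $E$} if for every $v\in E-E$ there is $f\in\Q^d$ with $Q(v)=f\cdot v$.
\end{definition}

\begin{lemma}\label{lem:sum}
Let $E$ be lattice-like, let $Q_1,Q_2,\dots$ be norms which are rational on $E$, and let $\gamma_1,\gamma_2,\dots$ be positive numbers. Then there are $c_k\in(0,\gamma_k]$ such that $N=\sum_kc_kQ_k$ is a norm and $\Delta_N(E)$ is null.
\end{lemma}

\begin{proof}
If $f\in q^{-1}\Z^d$, then the bounded set $f\cdot(E-E)$ lies within $|f|\e\delta$ of $q^{-1}\delta\Z$. Its measure is $O(\e)$ for every $\e$, so it is null. Hence every norm which is rational on $E$ has a compact null distance set.

We choose rational numbers $c_k\in(0,\gamma_k]$ inductively, with $c_kQ_k(x)\le2^{-k}|x|$. The partial sum $N_k=\sum_{i\le k}c_iQ_i$ is rational on $E$, so for some $r_k>0$ the closed $r_k$-neighborhood of $\Delta_{N_k}(E)$ has measure less than $1/k$. For all $l>k$ we require $c_lQ_l\le2^{-l}r_k$ on $E-E$. Then $\Delta_N(E)$ lies in each of these neighborhoods.
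\end{proof}

\subsection{The norms $Q_b$}

Choose $\beta\in(\alpha,1)$ with $s<d-\beta$, and an integer $r\ge d$ with $\beta-(d-1)/r>\alpha$. Let $u_i=(1,i,\dots,i^{d-1})$ for $1\le i\le r$. Any $d$ of these vectors are independent, so there is $c\in(0,1]$ such that every unit vector $w$ satisfies $|u_i\cdot w|\ge c$ for all but at most $d-1$ indices $i$. There is also $c'\in(0,1]$ such that, for every $m\ge1$ and every $i$, the set $D=\{-m,\dots,m\}^d$ has at least $c'm^{d-1}$ elements orthogonal to $u_i$.

We work in base $B=Km$. First choose the integer $K$ so that, for all $m\ge1$,
\begin{equation}\label{eq:K}
\frac{m\max_i|u_i|}{B-1}\le\frac c4,\qquad \frac{2\sqrt d\,m}{B-1}\le\frac14.
\end{equation}
Then fix $m$ so large that
\begin{equation}\label{eq:m}
m^{\beta-(d-1)/r}>B^\alpha,\qquad c'm^{d-\beta}>B^s.
\end{equation}

List $\Z^d\setminus\{0\}$ as $b_1,b_2,\dots$, with every vector repeated infinitely often. Choose integers $0=k_0<k_1<\cdots$ with $k_{n-1}/k_n\to0$, growing so quickly that, with $L_n=\lceil k_n^{1/4}\rceil$,
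\begin{equation}\label{eq:growth}
\begin{gathered}
\min\{\beta,1-\beta\}k_n-L_n>2k_{n-1},\\
(2m+1)^{d(k_{n-1}+1)}|b_n|^2\le k_n,\qquad \sum_{n\ge1}k_nB^{-L_n}\le\frac14.
\end{gathered}
\end{equation}
Let $T$ be the set of positive integers lying in none of the intervals $(\beta k_n,k_n+L_n]$. Then $\#(T\cap[1,p])\ge(\beta-o(1))p$. Let $\iota(j)\in\{1,\dots,r\}$ be congruent to $\lfloor\sqrt j\rfloor$ modulo $r$. With $h_j$ independent and uniform on $\{-m,\dots,m\}$, define
\[
\xi=\sum_{j\in T}B^{-j}h_ju_{\iota(j)},\qquad
Q_b(x)=\mathbb E\,|(b+\xi)\cdot x|\quad(b\in\Z^d\setminus\{0\}).
\]
By \eqref{eq:K} we always have $|\xi|\le1/4$.

\begin{lemma}\label{lem:Qb}
Each $Q_b$ is a norm of class $C^{1,\alpha}$.
\end{lemma}

\begin{proof}
Fix a unit vector $w$ and an integer $p$. Call $j\in T\cap[1,p]$ \emph{good} if $|u_{\iota(j)}\cdot w|\ge c$. Each value of $\iota$ occurs with density $1/r$, so the number $g$ of good indices is at least $(\beta-(d-1)/r-o(1))p$, uniformly in $w$.

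Condition on all $h_j$ for which $j$ is not good. By \eqref{eq:K}, two choices of the good digits which first differ at $j$ give values of $\xi\cdot w$ at least $cB^{-j}/2$ apart. So $\xi\cdot w$ falls in a given interval of length $cB^{-p}/4$ with probability at most $m^{-g}$. By \eqref{eq:m}, there is a constant $C$ such that
\begin{equation}\label{eq:smallball}
\mathbb P\big(|(b+\xi)\cdot w|\le\rho\big)\le C\rho^\alpha\qquad(|w|=1,\ \rho>0).
\end{equation}
It follows that $Q_b$ is a norm, and that it is differentiable at every $x\ne0$, with gradient $\mathbb E[\sgn((b+\xi)\cdot x)(b+\xi)]$. For unit vectors $w,w'$ the two signs can differ only if $|(b+\xi)\cdot w|\le(|b|+1)|w-w'|$. By \eqref{eq:smallball}, the gradient is $\alpha$-H\"older on the unit sphere.
\end{proof}

\subsection{A set with many injective projections}

Let $I_n=[(1-\beta)k_n-L_n,k_n+L_n]$ for $n\ge1$. These intervals are disjoint by \eqref{eq:growth}. A sequence $(x_i)_{i\ge0}$ in $\Z^d$ is \emph{admissible} if it obeys the following rules.
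\begin{enumerate}
\item If $i$ lies in no $I_n$, then $x_i$ is any element of $D$.
\item If $i\in I_n$, $k_n-i>L_n$, and $\iota$ is constant on $[k_n-i-L_n,k_n-i+L_n]$, then $x_i$ is any element of $D$ orthogonal to $u_{\iota(k_n-i)}$.
\item If $i=k_n$ with $n\ge1$, then $x_i=\ell\,b_n$, where $\ell\in\{1,2,\dots\}$ is the position of the word $(x_0,\dots,x_{k_{n-1}})$ in a fixed list of the admissible words of that length.
\item In all other cases $x_i=0$.
\end{enumerate}
By \eqref{eq:growth}, in rule (3) we have $\ell|b_n|^2\le k_n$. In particular $|x_i|=O(i+1)$, and
\[
E:=\Big\{\sum_{i\ge0}B^{-i}x_i:(x_i)\text{ is admissible}\Big\}
\]
is compact. Rule (3) is the offset of \cite{CGKKZ}. Rule (2) gives up $\beta$ in dimension in order to control a $\beta$-dimensional family of projections, as in the examples of Kaufman and Mattila \cite{KM}.

\begin{lemma}\label{lem:holderdim}
The set $E$ is lattice-like and $\dim E\ge s$.
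\end{lemma}

\begin{proof}
The digits with $0<|i-k_n|\le L_n$ vanish. Hence $E-E$ lies within $O(k_nB^{-k_n-L_n})=o(B^{-k_n})$ of $B^{-k_n}\Z^d$, and $E$ is lattice-like.

Suppose two admissible sequences first differ at $i$. Then $i$ falls under rule (1) or (2), so every $k_n>i$ satisfies $k_n>i+L_n$. The later digits under rules (1) and (2) contribute at most $B^{-i}/4$ to the difference of the sums, by \eqref{eq:K}. Those under rule (3) contribute at most $B^{-i}/4$, by \eqref{eq:growth}. The sums are therefore at least $B^{-i}/2$ apart.

At most $(\beta+o(1))p$ indices $i\le p$ lie in $\bigcup_nI_n$. Only $O(L_n\sqrt{k_n})$ indices of $I_n$ fall under rules (3) and (4), so there are $o(p)$ such indices up to $p$. The number of admissible words $(x_0,\dots,x_p)$ is thus at least $(c'm^{d-\beta})^{p}m^{-o(p)}$, which exceeds $B^{sp}$ for large $p$. Choosing the free digits independently and uniformly gives a measure on $E$ for which, when $p$ is large, sets of diameter less than $B^{-p}/2$ have mass at most $B^{-sp}$. The mass distribution principle gives $\dim E\ge s$.
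\end{proof}

\begin{lemma}\label{lem:injective}
For every $b\in\Z^d\setminus\{0\}$ and every choice of the digits $h_j$, the map $x\mapsto(b+\xi)\cdot x$ is injective on $E$.
\end{lemma}

\begin{proof}
Let $x\ne y$ be points of $E$ and put $v_i=x_i-y_i$. Write $a=b+\xi=\sum_{j\in T\cup\{0\}}B^{-j}a_j$, where $a_0=b$ and $a_j=h_ju_{\iota(j)}$. Take $n$ large with $b_n=b$, and abbreviate $k=k_n$, $L=L_n$. The two sequences differ before index $k_{n-1}$, so $v_k=(\ell-\ell')b$ with $\ell\ne\ell'$. Thus
\begin{equation}\label{eq:offset}
B^ka\cdot(x-y)=(\ell-\ell')\,a\cdot b+\sum_{i\ne k}\ \sum_{j\in T\cup\{0\}}B^{k-i-j}a_j\cdot v_i.
\end{equation}
Since $1/2\le a\cdot b\le2|b|^2$, the first term has absolute value in $[1/2,2k]$.

In the double sum, the terms with $i+j<k-L$ belong to $B^L\Z$. Those with $i+j>k+L$ add up to $O(k^2B^{-L})=o(1)$. Consider a term with $|i+j-k|\le L$. Then $j\le k+L$, which forces $j\le\beta k$ by the definition of $T$, and so $i\in I_n$. Under rule (4) we have $v_i=0$. Under rule (2) we have $j\ge1$ and $\iota(j)=\iota(k-i)$, so $a_j\cdot v_i=0$. All these terms vanish.

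For large $n$, then, \eqref{eq:offset} is congruent modulo $B^L$ to a number of absolute value between $1/4$ and $2k+1<B^L$. Hence it is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $v\in E-E$ be nonzero. By Lemma \ref{lem:injective}, $(b+\xi)\cdot v$ is a nonvanishing continuous function on the compact space of sequences $(h_j)$. Its sign therefore depends on finitely many digits only. The other digits are independent of these and have mean zero, so $f=\mathbb E[\sgn((b+\xi)\cdot v)(b+\xi)]$ belongs to $\Q^d$. As $Q_b(v)=f\cdot v$, the norm $Q_b$ is rational on $E$.

By Lemmas \ref{lem:sum}, \ref{lem:Qb} and \ref{lem:holderdim}, there are $c_b>0$ such that $N=\sum_bc_bQ_b$ converges in $C^{1,\alpha}$ on $\{1/2\le|x|\le2\}$ and $\Delta_N(E)$ is null. If $x$ and $y$ are linearly independent, some $b\in\Z^d$ satisfies $b\cdot x>|x|$ and $b\cdot y<-|y|$. Then $(b+\xi)\cdot x$ and $(b+\xi)\cdot y$ always have opposite signs, so $Q_b(x+y)<Q_b(x)+Q_b(y)$. Hence $N$ is strictly convex.
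\end{proof}

\section{The set $E$}\label{sec:construction}

We turn to Theorem \ref{thm:main}. The parameters of the previous section are no longer in use.

\subsection{Thin periodic sets with many windows}

Call $Y\subset\Z$ \emph{$\e$-thin} if $\#(Y\cap[0,p))\le\e p$ for every integer $p\ge1$. We need thin sets which contain a translate of any $r$ intervals of a given length. They are a variant of the universal sets studied in \cite{ABS}.

\begin{lemma}\label{lem:windows}
Let $r\ge1$ and $\e\in(0,1)$. For every integer $L\ge1$ there is an $\e$-thin periodic set $Y\subset\Z$, with period at most $C(r,\e)L^r$, which has the following property. For every set $A$ of at most $r$ integers there are arbitrarily large integers $k$ such that
\[
\Z\cap[k-e-L,\,k-e+L]\subset Y\qquad\text{for all }e\in A.
\]
\end{lemma}

\begin{proof}
Let $q=\lceil3rL/\e\rceil$ and choose primes $q_i\in(2^{i-1}q,2^iq]$ for $1\le i\le r$. The set $Y=\bigcup_i(q_i\Z+\{-L,\dots,L\})$ has period $\prod_iq_i\le(2^rq)^r$ and density $\theta\le\e$. The displayed property follows from the Chinese remainder theorem, and it is invariant under translation of $Y$. The function $p\mapsto\#(Y\cap[0,p))-\theta p$ is periodic on the nonnegative integers. If it attains its maximum at $p_0$, then $Y-p_0$ is $\e$-thin.
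\end{proof}

\subsection{Digit schemes}

Fix $0<s<d-1$. Choose integers $m,B\ge2$ such that, with $R=3\sqrt d\,m$,
\begin{equation}\label{eq:parameters}
B\ge4R,\qquad m^d>B^s,\qquad (2m)^d=B^{d-1-\kappa}\ \text{ for some }\kappa>0.
\end{equation}
One may take $m=\lceil B^{\sigma/d}\rceil$ with $s<\sigma<d-1$ and $B$ large. Let $D=\{0,\dots,m-1\}^d$. For a sequence $M=(M_j)_{j\ge0}$ of real $d\times d$ matrices, $\|M\|$ denotes the supremum of their operator norms. The constant sequence of identity matrices is written $I$.

\begin{definition}
A \emph{scheme} is a pair $(M,Z)$ with $\|M-I\|\le1/2$ and $Z\subset\Z$. It is \emph{periodic} if $M$ and $Z$ are periodic. We associate with it the compact sets
\begin{align*}
E(M,Z)&=\Big\{\sum_{j\ge0}B^{-j}M_jx_j:\ x_j\in D,\ x_j=0\text{ if }j\in Z\Big\},\\
V_j(M,Z)&=\Big\{\sum_{i\ge0}B^{-i}M_{j+i}v_i:\ v_i\in D-D,\ v_0\ne0,\ v_i=0\text{ if }j+i\in Z\Big\},
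\end{align*}
and we put $V(M,Z)=\bigcup_{j\ge0}V_j(M,Z)$.
\end{definition}

If two digit sequences first differ at level $j$, then the corresponding points of $E(M,Z)$ differ by an element of $B^{-j}V_j(M,Z)$. Elements of $D-D$ have length at most $R/3$, so in any of these series the terms with index at least $p$ add up to a vector of length at most $RB^{-p}$. In particular,
\begin{equation}\label{eq:size}
1/4\le|v|\le R\qquad\text{for }v\in V(M,Z).
\end{equation}
We record two more immediate facts.
\begin{enumerate}
\item[(F1)] If $(M',Z')$ is a scheme with $\|M'-M\|\le\tau$ and $Z'\supset Z$, then $V(M',Z')$ lies within $R\tau$ of $V(M,Z)$. The same holds for the difference sets of $E(M',Z')$ and $E(M,Z)$.
\item[(F2)] If $(M,Z)$ is periodic, then $V(M,Z)$ is compact and its radial projection to $S^{d-1}$ is null. Indeed, there are finitely many distinct sets $V_j$, and each is covered by $B^{(d-1-\kappa)p}$ balls of radius $RB^{-p}$ for every $p$.
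\end{enumerate}

The following proposition is one step of the construction.

\begin{proposition}\label{prop:step}
Let $(M,Z)$ be a periodic scheme, and let $\e,\tau\in(0,1)$ with $\|M-I\|+\tau\le1/2$. There exist a periodic scheme $(M',Z')$ and a norm
\[
P(x)=\max_{\omega\in\Omega}|b_\omega\cdot x|,\qquad \Omega\text{ finite},\quad b_\omega\in\Q^d,
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\|M'-M\|\le\tau$, and $Z'$ is the union of $Z$ and an $\e$-thin set.
\item[(b)] For some $\delta\in(0,1]$, the difference set of $E(M',Z')$ lies within $\tau\delta$ of $\delta\Z^d$.
\item[(c)] $(1-\tau)|x|\le P(x)\le(1+\tau)|x|$ for all $x$.
\item[(d)] At every point of $V(M',Z')$, exactly one $\omega$ attains the maximum defining $P$.
\end{enumerate}
\end{proposition}

\subsection{Interpreting the step}\label{subsec:setup}

Property (d) says that the differences of the set point into the interiors of the facets of the unit ball of $P$, with a margin that is uniform over all scales. This uniformity is what will allow us to smooth $P$.

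For a single level $j$ the argument resembles Lemma \ref{lem:injective}. A window of zero digits forces the values $|b_\omega\cdot v|$, for $v\in V_j$, close to an arithmetic progression. Translating one facet by a small offset moves its values into the gaps, where they cannot equal the values of the adjacent facets. The difficulty is that each offset adds a digit to $b_\omega$, and every such digit needs a further window when the next level is treated. By Lemma \ref{lem:windows} we can afford a bounded number of simultaneous windows. So we first perturb the matrices until each facet is met by a bounded number of levels in a period. This is where $\kappa>0$, and hence $s<d-1$, is needed.

We now fix the notation for the proof of Proposition \ref{prop:step}. Put
\[
t=\lceil d/\kappa\rceil,\qquad r=1+2t\cdot13^d.
\]
Let $n$ be a large integer and $\eta=B^{-n}$. Constants $C$ below do not depend on $n$. Let $Y$ be given by Lemma \ref{lem:windows} with $L=5n$, and set $Z'=Z\cup Y$. Let $J$ be the product of $2n$, the period of $Y$, and a fixed common period of $M$ and $Z$. Then $J$ is even and $2n\le J\le Cn^{r+1}$.

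For nonzero $v,w$ let $\rho(v,w)=\min_\pm\big|v/|v|\pm w/|w|\big|$; this is a metric on lines through the origin. Let $\Omega\subset S^{d-1}$ be a maximal set whose distinct elements are at $\rho$-distance at least $\eta$. Then $\#\Omega\le C\eta^{1-d}$, and every nonzero vector is within $\rho$-distance $\eta$ of $\Omega$. Distinct $\omega,\omega'\in\Omega$ are \emph{neighbors} if $\rho(\omega,\omega')\le6\eta$. By comparing volumes, $\omega$ and its neighbors number at most $13^d$.

\subsection{Estimating the number of levels in one direction}

\begin{lemma}\label{lem:levels}
If $n$ is large, there is a $J$-periodic sequence $M'$ of matrices with entries in $B^{-n}\Z$ such that $\|M'-M\|\le\tau$ and, for every $\omega\in\Omega$, the set
\[
S(\omega)=\{0\le j<J:\rho(v,\omega)\le3\eta\text{ for some }v\in V_j(M',\emptyset)\}
\]
has at most $2t$ elements.
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_{J-1}$ be random matrices whose entries are independent and uniform on $[-\tau/(2d),\tau/(2d)]$, and extend this sequence periodically. Obtain $M'_j$ by rounding the entries of $M_j+X_j$ down to $B^{-n}\Z$. Then $\|M'-M\|\le\tau/2+d\eta\le\tau$.

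Let $\mathcal A(j,\omega)$ be the event that for some word $v_0,\dots,v_{n-1}\in D-D$ with $v_0\ne0$, the vector
\begin{equation}\label{eq:truncated}
\sum_{i=0}^{n-1}B^{-i}(M_{j+i}+X_{j+i})v_i
\end{equation}
lies within $(d+4)R\eta$ of the line $\R\omega$. If $j\in S(\omega)$, then this event occurs: the witness $v$ is within $3R\eta$ of the line, truncation moves it by at most $R\eta$, and undoing the rounding moves it by at most $dR\eta$.

Fix a word, and choose a nonzero coordinate of $v_0$. Condition on all the random entries except the corresponding column of $X_j$. Since $n\le J$, the matrix $X_j$ occurs in \eqref{eq:truncated} only for $i=0$. So \eqref{eq:truncated} is uniformly distributed on a cube of side at least $\tau/d$, and it lies within $(d+4)R\eta$ of the line with probability at most $C\eta^{d-1}$. By \eqref{eq:parameters} there are at most $\eta^{-(d-1-\kappa)}$ words. Hence
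\begin{equation}\label{eq:conditional}
\mathbb P\big(\mathcal A(j,\omega)\mid X_i,\ i\not\equiv j\bmod J\big)\le C\eta^\kappa.
\end{equation}

Suppose $j_1<\dots<j_t$ lie in the same one of the halves $[0,J/2)$ and $[J/2,J)$. The event $\mathcal A(j,\omega)$ depends only on $X_j,\dots,X_{j+n-1}$, and $n\le J/2$. So the events for $j_2,\dots,j_t$ do not involve $X_{j_1}$. Applying \eqref{eq:conditional} to $j_1$, then to $j_2$, and so on, we find that all $t$ events occur with probability at most $(C\eta^\kappa)^t$. The probability that this happens for some $\omega$ and some such tuple is at most
\[
C\eta^{1-d}J^t\eta^{\kappa t}\le Cn^{(r+1)t}B^{-n}.
\]
This is less than $1$ for large $n$. For some outcome, therefore, every $S(\omega)$ has fewer than $t$ elements in each half.
\end{proof}

\subsection{Separating the facets by offsets}

\begin{proof}[Proof of Proposition \ref{prop:step}]
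Take $n$ large and $M'$ as in Lemma \ref{lem:levels}. The scheme $(M',Z')$ has period $J$, and (a) holds. The set $Y$ contains all integers of some interval $[p,p+10n]$ with $p\ge0$. Hence the difference set of $E(M',Z')$ lies within $RB^{-p-10n}$ of $B^{-p-n}\Z^d$, which gives (b).

For each $\omega\in\Omega$ choose $a_\omega\in B^{-3n}\Z^d$ with $|a_\omega-\omega|\le\eta^2/2$. We will take
\begin{equation}\label{eq:b}
b_\omega=\Big(\sum_{e\in A_\omega}B^{-e}\Big)a_\omega,
\end{equation}
where $A_\omega$ consists of $0$ and at most $2t$ integers greater than $3n$. For large $n$, any such choice satisfies $|b_\omega-\omega|\le\eta^2$.

For $j\in S(\omega)$ consider the compact set
\[
W(\omega,j)=\{v\in V_j(M',Z'):\rho(v,\omega)\le3\eta\}.
\]
By \eqref{eq:size}, we have $1/8\le|a_\omega\cdot v|\le2R$ on this set. Call the pair $(\omega,j)$ \emph{separated} if $|b_\omega\cdot v|\ne|b_{\omega'}\cdot v|$ for all $v\in W(\omega,j)$ and all neighbors $\omega'$ of $\omega$. By compactness, a separated pair stays separated under sufficiently small changes of the vectors \eqref{eq:b}.

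Start with $A_\omega=\{0\}$ for all $\omega$, and treat the finitely many pairs $(\omega,j)$ with $j\in S(\omega)$ in any order. Treating $(\omega,j)$ will add one element to $A_\omega$, so by Lemma \ref{lem:levels} no set $A_\omega$ ever has more than $2t$ nonzero elements.

To treat $(\omega,j)$, let $A$ be the union of the current sets $A_{\omega'}$, where $\omega'$ runs over $\omega$ and its neighbors. Then $\#A\le r$. By Lemma \ref{lem:windows} there are arbitrarily large $k$ with
\[
\Z\cap[j+k-e-5n,\,j+k-e+5n]\subset Y\qquad\text{for all }e\in A.
\]
Let $v=\sum_iB^{-i}M'_{j+i}v_i\in W(\omega,j)$, let $e\in A$ and let $\omega'\in\Omega$. We have
\[
B^{k-e}a_{\omega'}\cdot v=\sum_{i\ge0}B^{k-e-i}\,a_{\omega'}\cdot M'_{j+i}v_i,
\qquad a_{\omega'}\cdot M'_{j+i}v_i\in B^{-4n}\Z.
\]
The terms with $k-e-i>5n$ belong to $B^n\Z$. The terms with $|k-e-i|\le5n$ vanish, because $j+i\in Y$. The remaining terms add up to at most $2RB^{-5n-1}\le B^{-5n}$ in absolute value. Thus $B^{k-e}|a_{\omega'}\cdot v|$ is within $B^{-5n}$ of $B^n\Z$. Summing over the exponents in \eqref{eq:b}, we see that for every neighbor $\omega'$ the number
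\begin{equation}\label{eq:tie}
B^k\big(|b_\omega\cdot v|-|b_{\omega'}\cdot v|\big)
\end{equation}
is within $(4t+2)B^{-5n}<1/8$ of $B^n\Z$.

Now add $k$ to $A_\omega$. This increases \eqref{eq:tie} by $|a_\omega\cdot v|\in[1/8,2R]$. The new value is congruent modulo $B^n$ to a number in $(0,2R+1)\subset(0,B^n)$, so it is not zero. Hence $(\omega,j)$ is now separated. We take $k$ greater than $3n$ and than all earlier exponents, and so large that the pairs treated before stay separated. At the end of this process all pairs are separated.

It remains to check (c) and (d). For a unit vector $u$ we have $|\omega\cdot u|=1-\rho(u,\omega)^2/2$. Therefore
\[
1-\tfrac32\eta^2\le P(u)\le1+\eta^2,
\]
which gives (c). If $\omega$ attains the maximum at $u$, then $|\omega\cdot u|\ge1-\frac52\eta^2$, and so $\rho(u,\omega)\le3\eta$. Suppose that distinct $\omega,\omega'$ both attain the maximum at some $v\in V_j(M',Z')$. By periodicity we may assume $0\le j<J$. Then $\omega$ and $\omega'$ are neighbors, $j\in S(\omega)$ and $v\in W(\omega,j)$. This is impossible, since $(\omega,j)$ is separated.
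\end{proof}

\subsection{The construction of $E$}\label{subsec:limit}

By \eqref{eq:parameters} we can fix $\e\in(0,1)$ with $m^{d(1-\e)}\ge B^s$. Start from $(M^0,Z^0)=(I,\emptyset)$. At step $k\ge1$ apply Proposition \ref{prop:step} to $(M^{k-1},Z^{k-1})$, with parameters $2^{-k}\e$ and $\tau_k\le2^{-k-1}$. This gives a periodic scheme $(M^k,Z^k)$, a number $\delta_k$ and a norm $P_k$.

Using (d) and (F2), choose $0<\sigma_k<\min\{1/4,\tau_k\delta_k\}$ so small that the closed $\sigma_k$-neighborhood $U_k$ of $V(M^k,Z^k)$ has two properties: the maximum defining $P_k$ is attained by exactly one index at each point of $U_k$, and the radial projection of $U_k$ has measure less than $1/k$. At all later steps $l>k$ we require $R\tau_l\le2^{k-l}\sigma_k$.

The sequences $M^k$ converge to a sequence $M$ with $\|M-I\|\le1/2$ and $R\|M-M^k\|\le\sigma_k$. The set $Z=\bigcup_kZ^k$ is $\e$-thin. We define
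\[
E:=E(M,Z),\qquad \Sigma:=\big\{v/|v|:v\in\overline{V(M,Z)}\big\}.
\]
The set $\Sigma$ is compact and symmetric, and every nonzero element of $E-E$ is a positive multiple of a point of $\Sigma$. By (F1) we have $\overline{V(M,Z)}\subset U_k$ for all $k$. Consequently:
\begin{enumerate}
\item[(P1)] $\Sigma$ has surface measure zero;
\item[(P2)] for every $k$, at each point of $\Sigma$ exactly one index attains the maximum defining $P_k$.
\end{enumerate}
Also, by (b) and (F1), the set $E-E$ lies within $2\tau_k\delta_k$ of $\delta_k\Z^d$. Hence $E$ is lattice-like.

\section{Dimension, measure and curvature computations}\label{sec:computations}

We keep the notation of Subsection \ref{subsec:limit} and complete the proof of Theorem \ref{thm:main}.

\subsection{The lower bound $\dim E\ge s$}

Choose the digits $x_j\in D$, $j\notin Z$, independently and uniformly, and let $\mu$ be the resulting measure on $E$. By \eqref{eq:size}, two points of $E$ at distance less than $B^{-p}/4$ have the same digits at all levels below $p$. Since $Z$ is $\e$-thin, every set of diameter less than $B^{-p}/4$ has $\mu$-measure at most $m^{-d(1-\e)p}\le B^{-sp}$. The mass distribution principle gives $\dim E\ge s$.

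\subsection{The set $\Sigma$ is totally disconnected}

Let $\Sigma'\subset\Sigma$ be connected. By (P2), the maximizing index $\omega$ for $P_k$ and the sign of $b_\omega\cdot u$ are locally constant for $u\in\Sigma$. So there is a single vector $f_k=\pm b_\omega$ with $P_k(u)=f_k\cdot u$ on $\Sigma'$. By (c) we have $|f_k|\le1+\tau_k$ and $f_k\cdot u\ge1-\tau_k$ for $u\in\Sigma'$. Hence $f_k\to u$ for every $u\in\Sigma'$, and $\Sigma'$ has at most one point.

\subsection{Rounding the polytopes}

The following device is standard in renorming theory; compare \cite{DFH}.

\begin{lemma}\label{lem:smoothing}
Let $p_1,\dots,p_l$ be seminorms, each smooth outside its kernel, such that $P=\max_ip_i$ is a norm. Let $V\subset S^{d-1}$ be a compact set at each point of which exactly one index attains the maximum. For every $\theta\in(0,1)$ there is a smooth norm $Q$ with $P\le Q\le P/(1-\theta)$ which equals $P$ on a neighborhood of $V$.
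\end{lemma}

\begin{proof}
After decreasing $\theta$, we may assume that at each point of a neighborhood $U$ of $V$ all but one of the $p_i$ are less than $(1-\theta)P$. Let $\varphi$ be a smooth convex nondecreasing function which vanishes exactly on $(-\infty,1-\theta]$ and has $\varphi(1)=1$. The function $\Phi=\sum_i\varphi\circ p_i$ is smooth, convex and even, and
\[
\{P\le1-\theta\}\subset\{\Phi\le1\}\subset\{P\le1\}.
\]
Let $Q$ be the norm with unit ball $\{\Phi\le1\}$. Where $\Phi(x)=1$, convexity gives $x\cdot\nabla\Phi(x)\ge1$, so $Q$ is smooth by the implicit function theorem. For $x\in U$ we have $\Phi(x/P(x))=1$, and hence $Q(x)=P(x)$.
\end{proof}

By (P2), we can apply the lemma to $P_k$ with $V=\Sigma$ and $\theta=2^{-k}$. We obtain smooth norms $Q_k$ which converge to the Euclidean norm uniformly on $S^{d-1}$. By homogeneity $Q_k=P_k$ on $E-E$, so each $Q_k$ is rational on $E$.

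\subsection{Adding curvature away from $\Sigma$}

The Hessian $D^2Q(x)$ of a smooth norm is positive semidefinite and annihilates $x$. It has rank $d-1$ exactly when the unit sphere of $Q$ has positive Gaussian curvature at $x/Q(x)$.

Let $u\in S^{d-1}\setminus\Sigma$. Choose $\gamma$ with $\max_{w\in\Sigma}(u\cdot w)^2<\gamma<1$, and consider the ellipsoidal norm
\[
q(x)=\Big(\frac{|x|^2+(u\cdot x)^2}{1+\gamma}\Big)^{1/2}.
\]
Then $q(u)>1>\max_\Sigma q$. For large $k$ we therefore have $q(u)>Q_k(u)$, while $q<Q_k$ on $\Sigma$. Apply Lemma \ref{lem:smoothing} to $\max\{q,Q_k\}$ with $V=\Sigma\cup\{u\}$. The resulting smooth norm $Q^u$ equals $Q_k$ on $\Sigma$, so it is rational on $E$. It equals $q$ on a neighborhood of $u$, so its Hessian has rank $d-1$ there. Countably many of these neighborhoods, say those of $u_1,u_2,\dots$, cover $S^{d-1}\setminus\Sigma$.

\subsection{The norm $N$}

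\begin{proof}[Proof of Theorem \ref{thm:main}]
Arrange the norms $Q_k$ and $Q^{u_i}$ in a single sequence $\widetilde Q_1,\widetilde Q_2,\dots$. Choose $\gamma_l>0$ so that the $C^l$ norm of $\gamma_l\widetilde Q_l$ on $\{1/2\le|x|\le2\}$ is at most $2^{-l}$. Since $E$ is lattice-like, Lemma \ref{lem:sum} gives a norm
\[
N=\sum_lc_l\widetilde Q_l,\qquad 0<c_l\le\gamma_l,
\]
for which $\Delta_N(E)$ is null. By the choice of $\gamma_l$ and homogeneity, $N$ is smooth and the series may be differentiated term by term.

If $N(x+y)=N(x)+N(y)$, then the same equality holds for each summand, and in particular for each $Q_k$. Letting $k\to\infty$ gives $|x+y|=|x|+|y|$, so $x$ and $y$ are linearly dependent. Thus $N$ is strictly convex.

At every $u\in S^{d-1}\setminus\Sigma$ some summand has a Hessian of rank $d-1$, and therefore so does $N$. Hence the unit sphere of $N$ has positive Gaussian curvature outside the image of $\Sigma$ under the diffeomorphism $u\mapsto u/N(u)$. This image is compact and totally disconnected, and it is null by (P1).
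\end{proof}

\begin{remark}
The curvature of our norms does vanish somewhere, so Theorem \ref{thm:main} says nothing about the conjecture for everywhere positively curved norms discussed in \cite{GIOW}. We have not determined the threshold for smooth norms in the plane, or whether the exponent $d-\alpha$ in Theorem \ref{thm:holder} is optimal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABS} N. Alon, B. Bukh and B. Sudakov, \emph{Discrete Kakeya-type problems and small bases}, Israel J. Math. 174 (2009), 285--301.

\bibitem{ABW} I. Altaf, R. Bushling and B. Wilson, \emph{Distance sets bounds for polyhedral norms via effective dimension}, arXiv:2305.06937.

\bibitem{BDN} C. J. Bishop, H. Drillick and D. Ntalampekos, \emph{Falconer's $(K,d)$ distance set conjecture can fail for strictly convex sets $K$ in $\R^d$}, Rev. Mat. Iberoam. 37 (2021), 1953--1968.

\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

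\bibitem{CGKKZ} F. Coen, N. Gillman, T. Keleti, D. King and J. Zhu, \emph{Large sets with small injective projections}, arXiv:1906.06288.

\bibitem{DFH} R. Deville, V. Fonf and P. H\'ajek, \emph{Analytic and polyhedral approximation of convex bodies in separable polyhedral Banach spaces}, Israel J. Math. 105 (1998), 139--154.

\bibitem{EIT} S. Eswarathasan, A. Iosevich and K. Taylor, \emph{Fourier integral operators, fractal sets, and the regular value theorem}, Adv. Math. 228 (2011), 2385--2402.

\bibitem{F85} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika 32 (1985), 206--212.

\bibitem{F04} K. J. Falconer, \emph{Dimensions of intersections and distance sets for polyhedral norms}, Real Anal. Exchange 30 (2004/05), 719--726.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

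\bibitem{H} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973), 1--11.

\bibitem{IMT} A. Iosevich, M. Mourgoglou and K. Taylor, \emph{On the Mattila--Sj\"olin theorem for distance sets}, Ann. Acad. Sci. Fenn. Math. 37 (2012), 557--562.

\bibitem{KM} R. Kaufman and P. Mattila, \emph{Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975), 387--392.

\bibitem{KL} S. Konyagin and I. {\L}aba, \emph{Separated sets and the Falconer conjecture for polygonal norms}, arXiv:math/0407503.

\bibitem{M} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, Cambridge, 2015.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
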